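\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Sq}{\mathbf{Sq}}
\newcommand{\st}[1]{{}^{*}#1}

\title{On Hilbert's Tenth Problem for Diagonal Quadratic Equations\\ over Number Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study systems of diagonal quadratic equations over rings of algebraic numbers. B\"uchi asked whether the solvability of such systems over $\Z$ is decidable, and Xiao has announced a negative answer. For other rings of integers, undecidability has so far rested on hypotheses such as the Bombieri--Lang conjecture. We show unconditionally that over every finitely generated subring $R$ of a number field, some fixed diagonal system defines the pairs of consecutive squares. It follows that (i) multiplication in $R$ is positive-existentially definable from addition and the set of squares; and (ii) Hilbert's tenth problem for diagonal quadratic systems is undecidable over $R$, and indeed over every finitely generated commutative ring of characteristic zero. The proof rests on the structure of norm equations, combined with Evertse's theorem on vanishing sums of $S$-integers.
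\end{abstract}

\section{Introduction}

In 1970 Matiyasevich, completing the work of Davis, Putnam, and Robinson, showed that every recursively enumerable set of integers is Diophantine, and hence that Hilbert's tenth problem is undecidable~\cite{Mat}. Attention soon turned to other rings. Denef treated quadratic rings of integers in 1975~\cite{Den}, but arbitrary rings of integers took another half-century: they were settled by Koymans and Pagano~\cite{KP} and by Alp\"oge, Bhargava, Ho, and Shnidman~\cite{ABHS}. Through a reduction of Eisentr\"ager~\cite{Eis}, undecidability now extends to all infinite finitely generated commutative rings.

A second line of enquiry asks how simple the equations can be made. By a \emph{diagonal system} we mean a finite system of the form
\[
  a_{i0}y_0^2 + a_{i1}y_1^2 + \cdots + a_{in}y_n^2 = b_i \qquad (1 \le i \le m)\, ,
\]
whose coefficients are rational integers unless stated otherwise. Its solvability in a ring $R$ is a positive-existential sentence about the structure $\langle R; 0, 1, +, \Sq\rangle$, where $\Sq$ is the set of squares of $R$. In the 1970s B\"uchi raised the decision problem for diagonal systems over $\Z$, and proposed a way of recovering multiplication: one should show that, for some $M$, the conjunction
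\begin{equation}\label{eq:buchi}
  \bigwedge_{i=0}^{M-1} \Sq(y + 2ix + i^2)
\end{equation}
forces $y = x^2$. The existence of such an $M$ is known as \emph{B\"uchi's problem} for $R$. Both questions have since been studied over many rings; see the accounts in~\cite{Lip90,Maz,PPV}.

Vojta~\cite{Voj} solved B\"uchi's problem assuming the Bombieri--Lang conjecture, by an argument valid over every number field (see also~\cite{Pas}). Unconditional analogues hold in function fields of zero or large characteristic~\cite{Voj,SV}. Over $\Z$, Xiao~\cite{Xiao} has announced that $M=5$ suffices. His argument works with factorisations of positive integers, and its conclusion is false in larger rings: in $\Z[1/3]$, the squares of $\frac{11}{9}, \frac{50}{9}, \frac{71}{9}, \frac{88}{9}, \frac{103}{9}$ are a known counterexample. To our knowledge, the decision problem for diagonal systems has remained open for every ring of integers or $S$-integers other than $\Z$.

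This paper settles it for all of them. By a \emph{number ring} we mean a finitely generated subring of a number field; this covers rings of integers, rings of $S$-integers, and orders. We prove the following, without any unproved hypothesis and without using Xiao's theorem:
\begin{enumerate}
\item Over every number ring $R$, some diagonal system defines the set of pairs $(r^2, (r+1)^2)$ with $r \in R$ (Thm.~\ref{thm:consec}).
\item Multiplication is positive-existentially definable, without parameters, in $\langle R; 0, 1, +, \Sq\rangle$, and the solvability of diagonal systems in $R$ is undecidable. If coefficients from the ring are allowed, undecidability holds over every finitely generated commutative ring of characteristic zero (Thm.~\ref{thm:undec}).
\end{enumerate}

Part of our argument resembles an idea that Bacik, Nieuwveld, Ouaknine, Vahanwala, Venkatesh, and Wieser~\cite[Secs.~3 and~4]{BNOVVW} use to prove the \emph{decidability} of single-variable theories over $\Z$. They eliminate the variable between two square constraints to obtain a norm equation, which is either a difference of squares or a Pell equation. Its infinite families of solutions are Laurent polynomials in a unit, and a relation that holds infinitely often between such families must be an identity of Laurent polynomials. We consider norm equations whose right-hand side is allowed to vary. The outcome (Prop.~\ref{prop:norm}) is a B\"uchi-type statement for quadratic polynomials whose middle coefficient is small. The remaining work consists in forcing that smallness by means of diagonal equations alone.

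To do so, we first gain control of non-zero elements, then of units, and finally dominate an arbitrary element by a unit. The same three stages occur in the work of Lipshitz~\cite{Lip77} and Mart\'inez-Ranero~\cite{MR} on addition and \emph{divisibility}, the latter also relying on unit equations. When $R$ has only finitely many units we use Pell units instead, together with Pad\'e approximation in the manner of Beukers~\cite{Beu} and of the literature on squares with few digits~\cite{Sza,BS}.

Here are some concrete instances of our results:
\begin{itemize}
\item \emph{No algorithm decides whether a diagonal system has a solution in Gaussian integers.} By contrast, the positive-existential theory of addition and divisibility over this ring is decidable, by a theorem of Lipshitz (see~\cite{MR}).
\item \emph{No algorithm decides whether a diagonal system has a solution in terminating decimals.} This is the case $R = \Z[1/10]$.
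\item \emph{For each number field $K$ there is a fixed tuple of diagonal quadratic forms such that the set of integer vectors it represents over $\OO_K$ is not computable.} Undecidability therefore persists when the number of variables is bounded.
\end{itemize}

We end the introduction with the limits of the method. We do not solve B\"uchi's problem itself: our systems replace~\eqref{eq:buchi}, and we prove that they exist without computing them. They necessarily depend on $R$. Indeed, if $(y_j)$ and $(y_j')$ are integer solutions corresponding to $r = 0$ and $r = 1$, then the algebraic integers $(2y_j'^2 - y_j^2)^{1/2}$ solve the same system and yield the spurious pair $(2,7)$. Finally, our arguments use integrality, as well as the splitting of a difference of squares into linear factors. They therefore say nothing about diagonal systems over fields, or about higher powers.

\section{Technical Preliminaries}

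\subsection*{Number Rings and Heights}

The integral closure of a number ring $R$ in its field of fractions is a ring of $S$-integers, in which $R$ has finite index. Hence $R/aR$ is finite for all $a \neq 0$. By Dirichlet's unit theorem, $R$ has a unit of infinite order unless it is $\Z$ or an order in an imaginary quadratic field.

Let $L$ be a number field. We normalise its absolute values so that the product formula holds and $h(x) = \sum_v \log\max(1,|x|_v)$ is the absolute logarithmic height. We have $h(xy) \le h(x)+h(y)$ and $h(x+y) \le h(x)+h(y)+\log 2$, and $h(x^n) = |n|\,h(x)$ for $x \ne 0$. By Northcott's theorem, $L$ has only finitely many elements of bounded height. In particular, the heights of the non-zero elements of $L$ other than its finitely many roots of unity are bounded away from $0$.

Let $S$ be a finite set of places of $L$ containing the archimedean ones, and let $\OO_S$ be the ring of $S$-integers. For non-zero $x \in \OO_S$ put
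\[
  \nu(x) = \sum_{v \in S} \log |x|_v \, .
\]
Then $0 \le \nu(x) \le h(x)$ and $\nu(xy) = \nu(x)+\nu(y)$, and $\nu(x) = 0$ exactly when $x$ is an $S$-unit.

\subsection*{Diophantine Equations}

We need three classical results. The first is a consequence of the Subspace Theorem.

\begin{lemma}[Evertse]\label{lem:evertse}
For each $m \ge 1$ there is a constant $c = c(L,S,m)$ with the following property. If $x_0, \dots, x_m \in \OO_S$ satisfy $x_0 + \cdots + x_m = 0$, and no non-empty proper subsum vanishes, then for all $i,j$,
\[
  h(x_i/x_j) \le c + 2\big(\nu(x_0) + \cdots + \nu(x_m)\big)\, .
\]
\end{lemma}

Indeed, by~\cite[Thm.~1]{Eve} the solutions of this kind with $\sum_l \nu(x_l) \le \frac12 h(x_0 : \cdots : x_m)$ represent only finitely many projective points, and $h(x_i/x_j) \le h(x_0 : \cdots : x_m)$.

\begin{lemma}[Faltings~\cite{Fal}]\label{lem:faltings}
If $g \in L[t]$ is square-free of degree at least $5$, then $g(t)$ is a square in $L$ for only finitely many $t \in L$.
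\end{lemma}

\begin{lemma}[Chevalley~\cite{Che}]\label{lem:chevalley}
For every subgroup of finite index in $\OO_L^\times$, there is an integer $M \ge 1$ such that the subgroup contains all units congruent to $1$ modulo $M$.
\end{lemma}

\subsection*{Ultrapowers}

Given an ultrafilter, we write $\st{E}$ for the corresponding ultrapower of a set $E$, and regard $E$ as a subset of $\st{E}$. The functions $h$ and $\nu$ extend to ultrapowers, with values in $\st{\mathbb{R}}$. We use \L o\'s's theorem freely. Thus the inequalities above remain valid in $\st{L}$, a finite set is equal to its ultrapower, and an element of $L$ that is a square in $\st{L}$ is a square in $L$. For non-negative $\alpha, \beta \in \st{\mathbb{R}}$, the notation $\alpha = O(\beta)$ means that $\alpha \le c\beta$ for some ordinary real number $c$. An element of $\st{\mathbb{R}}$ is \emph{infinite} if its absolute value exceeds every real number.

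\begin{lemma}\label{lem:progression}
Let $a, b \in \st{L}$ with $a \ne 0$, and let $\lambda \ge 2$ be an integer. If $a$ and all the elements $a + \lambda^j b$ with $j \in \N$ are squares in $\st{L}$, then $b = 0$.
\end{lemma}
\begin{proof}
The polynomial $\prod_{j=0}^{4}(1+\lambda^j t)$ takes a square value at $t = \lambda^i b/a$ for every $i \in \N$. By Lem.~\ref{lem:faltings} it does so at only finitely many points of $\st{L}$.
\end{proof}

\subsection*{Pad\'e Approximants}

The \emph{length} of a polynomial is the sum of the absolute values of its coefficients.

\begin{lemma}\label{lem:pade}
For all integers $1 \le b \le a$ there are polynomials $P_{a,b}, Q_{a,b} \in \Z[z]$, of degrees $a$ and $b$ and of length at most $64^a$, such that:
\begin{enumerate}
\item[(i)] $|P_{a,b}(z) - \sqrt{1+z}\, Q_{a,b}(z)| \le 3 \cdot 64^a\, |z|^{a+b+1}$ whenever $|z| < 1$; and
\item[(ii)] $P_{a+1,b}\,Q_{a,b} - P_{a,b}\,Q_{a+1,b}$ is a non-zero constant multiple of $z^{a+b+1}$.
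\end{enumerate}
\end{lemma}
\begin{proof}
We take the classical Pad\'e approximants to the square root,
\[
  P_{a,b} = 4^a \sum_{j=0}^{a} \binom{b+\frac12}{j}\binom{a+b-j}{b} z^j \, , \qquad
  Q_{a,b} = 4^a \sum_{j=0}^{b} \binom{a-\frac12}{j}\binom{a+b-j}{a} z^j \, ,
\]
for which $P_{a,b} - \sqrt{1+z}\,Q_{a,b}$ vanishes to order at least $a+b+1$ at $0$; see~\cite{Beu,BB}. Their leading coefficients are non-zero, and all their coefficients are integers because $\sqrt{1+4z} \in \Z[[z]]$. The Taylor coefficients of $\sqrt{1+z}$ are at most $1$ in absolute value, so those of $(1+z)^{b+1/2}$ and $(1+z)^{a-1/2}$ are at most $2^a$. Both lengths are therefore at most $4^a \cdot 2^a \cdot 2^{a+b+1} \le 64^a$. Item (i) now follows from Schwarz's lemma on the unit disc. The polynomial in (ii) has degree exactly $a+b+1$, and vanishes to at least that order at $0$.
\end{proof}

\section{Consecutive Squares}\label{sec:consec}

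Throughout this section and the next, $R$ is a number ring with field of fractions $K$. Our goal is the following theorem.

\begin{theorem}\label{thm:consec}
There is a diagonal system $\Sigma$, with integer coefficients and unknowns $y_0, \dots, y_n$, such that
\[
  \{ (y_0^2, y_1^2) \mid (y_0, \dots, y_n) \in R^{n+1} \text{ is a solution of } \Sigma \} = \{ (r^2, (r+1)^2) \mid r \in R \}\, .
\]
\end{theorem}

We begin by trading the search for $\Sigma$ for a statement about additive maps, along the lines of the usual preservation argument for primitive-positive definability. Let $A = R^{\N}$ be the ring of all sequences in $R$, and identify $R$ with the constant sequences. Call a sequence \emph{regular} if none of its coordinates is zero.

\begin{definition}
A \emph{square-preserving map} is an additive map $\phi \colon A \to \st{K}$, for some ultrapower $\st{K}$, such that $\phi(1) = 1$ and, for each $a \in A$, the value $\phi(a^2)$ is the square of an element of $\st{R}$.
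\end{definition}

\begin{proposition}\label{prop:reduction}
Suppose that $\phi(x^2) = \phi(x)^2$ for every square-preserving map $\phi$ and every $x \in A$. Then Thm.~\ref{thm:consec} holds.
\end{proposition}
\begin{proof}
Let $x \in A$ enumerate $R$. For each finite set $E \subseteq A$ containing $x$ and $x+1$, take unknowns $(y_a)_{a \in E}$, and let $\Sigma_E$ consist of all equations $\sum_{a \in E} c_a y_a^2 = c$ with integer coefficients such that $\sum_{a \in E} c_a a^2 = c$ holds in $A$. These equations form a finitely generated group, so $\Sigma_E$ is equivalent to a finite system. By projecting onto coordinates, we see that for every $r \in R$ it has a solution with $y_x = r$ and $y_{x+1} = r+1$.

If the theorem fails, then each $\Sigma_E$ also has a solution in $R$ for which $(y_x^2, y_{x+1}^2)$ is not of the form $(r^2,(r+1)^2)$. Choose an ultrafilter on the collection of all $E$ that contains $\{E \mid a \in E\}$ for every $a \in A$. The chosen solutions give elements $y_a \in \st{R}$, for $a \in A$, that satisfy every $\Sigma_E$. Moreover, $(y_x^2,y_{x+1}^2)$ is not of the form $(r^2,(r+1)^2)$ with $r \in \st{R}$. Put
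\[
  \phi(a) = \tfrac12 \big(y_{a+1}^2 - y_a^2 - 1\big) \, .
\]
After multiplication by $2$, each of the identities $\phi(1) = 1$, $\phi(a+b) = \phi(a)+\phi(b)$, and $\phi(a^2) = y_a^2$ is an equation of some $\Sigma_E$. Hence $\phi$ is square-preserving. By hypothesis $r = \phi(x)$ satisfies $r^2 = y_x^2$. Thus $r = \pm y_x \in \st{R}$ and $y_{x+1}^2 = (r+1)^2$, a contradiction.
\end{proof}

From now on we fix a square-preserving map $\phi$. Since $2a = (a+1)^2 - a^2 - 1$, we have
\begin{equation}\label{eq:integral}
  \phi(2A) \subseteq \st{R}\, .
\end{equation}
We shall need a supply of units, and accordingly distinguish two cases.

\smallskip
\textbf{Case (1)}: $R$ has a unit of infinite order. Let $\varepsilon$ be such a unit, and put $\delta = 1$.

\textbf{Case (2)}: $R$ is $\Z$ or an imaginary quadratic order. Put $\varepsilon = 3+2\sqrt2$ and $\delta = \sqrt2$.

\smallskip
In both cases let $L = K(\delta)$ and $A' = R[\delta]^{\N}$, and let $\Gamma \subseteq A'$ be the group of sequences of integer powers of $\varepsilon$. In Case (2) we have $\sqrt2 \notin K$, so that $A' = A \oplus A\sqrt2$. We then write $\overline{a+b\sqrt2} = a - b\sqrt2$, and extend $\phi$ by $\phi(a+b\sqrt2) = \phi(a)+\phi(b)\sqrt2$. Note that $\overline{N} = N^{-1}$ for $N \in \Gamma$.

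Choose a finite set $S$ of places of $L$, containing the archimedean ones, such that $R[\delta,\frac12] \subseteq \OO_S$. Then $\phi \colon A' \to \st{\OO_S}$ is $\Z[\delta]$-linear. Fix two distinct primes $p, q \ge 5$ that are not invertible in $\OO_S$. Every element of $A'$ congruent to $1$, $2$, $3$, or $4$ modulo $p$ is regular.

\begin{lemma}\label{lem:nonzero}
If $\tau \in A'$ is regular, then $\phi(\tau) \ne 0$.
\end{lemma}
\begin{proof}
We first show that $I = \{a \in A \mid \phi(a) = 0\}$ is a prime ideal of $A$. For all $u, v \in A$ and $i \in \Z$, the element
\[
  \phi((u+iv)^2) = \phi(u^2) + 2i\,\phi(uv) + i^2\phi(v^2)
\]
is a square in $\st{K}$. We draw two conclusions.
\begin{enumerate}
\item[(a)] \emph{If $uv \in I$, then $u^2 \in I$ or $v^2 \in I$.} This is Lem.~\ref{lem:progression} with $\lambda = 4$.
\item[(b)] \emph{If $v^2 \in I$, then $uv \in I$ for all $u$.} When $\phi(u^2) \ne 0$, this is Lem.~\ref{lem:progression} with $\lambda = 2$. When $\phi(u^2) = 0$, all the elements $2i\,\phi(uv)$ are squares. As some integer is not a square in $K$, this again forces $\phi(uv) = 0$.
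\end{enumerate}
Taking $u = 1$ shows that $v \in I$ if and only if $v^2 \in I$. Hence $I$ is an ideal by (b), and it is prime by (a).

Now let $\tau = (\tau_j)_j \in A$ be regular. We use a familiar device for expressing non-vanishing (cf.~\cite{DL}). The ring $R/\tau_j R$ is a product of finite local rings, in each of which $p$ or $q$ is a unit. So $\tau_j$ divides $(1-p^{n_j})(1-q^{n_j})$ for some $n_j \ge 1$, and $\tau$ divides $(1-pu)(1-qv)$ for some $u, v \in A$. If $\tau$ were in $I$, we would have $p\,\phi(u) = 1$ or $q\,\phi(v) = 1$, contrary to the choice of $p$ and $q$.

Finally, in Case (2), suppose that $\tau = a+b\sqrt2$ is regular and $\phi(\tau) = 0$. Then $a, b \in I$, so $I$ contains the regular element $\tau\overline{\tau} = a^2 - 2b^2$, which we have just excluded.
\end{proof}

The next proposition is the core of the proof, and does not involve $\phi$. Two of the square constraints in its statement differ by a constant multiple of $T$, which gives a norm equation. We show that large solutions of these norm equations behave like Laurent polynomials, and then compare coefficients.

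\begin{proposition}\label{prop:norm}
Let $\lambda \in \OO_S^\times$ have infinite order. There is a constant $C$ with the following property. Let $X, T, Y \in \OO_S$ with $T \ne 0$, and suppose that the fourteen elements
\begin{equation}\label{eq:fourteen}
  \lambda^{2j}X \pm 2\lambda^j T + Y \qquad (0 \le j \le 6)
\end{equation}
are squares in $L$. Then either $XY = T^2$, or $h(X/T)$ and $h(Y/T)$ are at most $C(1+\nu(T))$.
\end{proposition}
\begin{proof}
Suppose not. Take a counterexample for each $C \in \N$, and pass to an ultrapower over a non-principal ultrafilter on $\N$; within this proof, stars refer to that ultrapower. We obtain $X, T, Y \in \st{\OO_S}$ satisfying the hypotheses, with $XY \ne T^2$. Put $B = 1+\nu(T)$, $x = X/T$, and $y = Y/T$. By construction, $x$ and $y$ do not both lie in the subfield
\[
  L_0 = \{ z \in \st{L} \mid h(z) = O(B) \} \, .
\]

Let $G$ be the group of quotients $u/u'$ of non-zero elements of $\st{\OO_S}$ such that $\nu(u)$ and $\nu(u')$ are $O(B)$. Every $z \in L^\times$ becomes an algebraic integer upon multiplication by a positive integer of height at most $[L:\Q]\,h(z)$, so $L_0^\times \subseteq G$. The group $G/L_0^\times$ has no element of order $2$, since $h(z^2) = 2h(z)$.

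We claim that elements of $G$ from distinct cosets of $L_0^\times$ are linearly independent over $L_0$. Indeed, a shortest linear relation has at least two terms and no vanishing non-empty proper subsum. After clearing denominators, its terms are elements of $\st{\OO_S}$ on which $\nu$ is $O(B)$. By Lem.~\ref{lem:evertse} their ratios lie in $L_0$, a contradiction. Thus each element $z$ of the $L_0$-span $V$ of $G$ is uniquely a finite sum of \emph{components} $z_\gamma \in \gamma \cup \{0\}$, indexed by the cosets $\gamma \in G/L_0^\times$ and depending $L_0$-linearly on $z$. The \emph{support} of $z$ is the set of $\gamma$ with $z_\gamma \ne 0$.

Let $w_j^{+}, w_j^{-} \in \st{\OO_S}$ be square roots of the two elements~\eqref{eq:fourteen}. As $2$ is an $S$-unit, $u_j = (w_j^+ + w_j^-)/2$ and $v_j = (w_j^+ - w_j^-)/2$ lie in $\st{\OO_S}$. They satisfy
\[
  u_j v_j = \lambda^j T \qquad\text{and}\qquad u_j^2 + v_j^2 = \lambda^{2j}X + Y \, .
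\]
In particular $\nu(u_j), \nu(v_j) \le \nu(T)$. Hence $a_j = u_j^2/T$ and $b_j = v_j^2/T$ belong to $G$, and writing $t_j = \lambda^{2j}$ we have
\begin{equation}\label{eq:laurent}
  a_j b_j = t_j \qquad\text{and}\qquad a_j + b_j = t_j x + y \, .
\end{equation}
The equations for $j = 0, 1$ show that $x, y \in V$, and that the union $\Omega$ of their supports has at most four elements. It contains a non-trivial coset $\gamma$, because $x$ and $y$ are not both in $L_0$.

For each coset in $\Omega$, the corresponding component of $t_j x + y$ vanishes for at most one $j$. So there are at least three indices $j$ for which $t_j x + y$ has support exactly $\Omega$. For such $j$, by~\eqref{eq:laurent}, one of $a_j, b_j$ lies in $\gamma$ and the other in $\gamma^{-1} \ne \gamma$. Therefore $\Omega = \{\gamma, \gamma^{-1}\}$. Denoting the two components by the subscripts $+$ and $-$, we find that
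\[
  (t x_+ + y_+)(t x_- + y_-) = t
\]
for three values of $t$, and hence identically. Thus $x_+x_- = y_+y_- = 0$ and $x_+y_- + x_-y_+ = 1$. By symmetry we may assume that $x_+y_- \ne 0$. Then $x_- = y_+ = 0$, and so $xy = x_+y_- = 1$. This contradicts $XY \neq T^2$.
\end{proof}

We return to the map $\phi$, and record the pairs to which Prop.~\ref{prop:norm} applies.

\begin{definition}
A pair $(z,z')$ of regular elements of $A'$ is \emph{admissible} if $z, z' \in A$, or if we are in Case (2) and $z' = \overline{z}$.
\end{definition}

\begin{lemma}\label{lem:admissible}
There is a real constant $C$ such that, for every admissible pair $(z,z')$, the elements $X = \phi(z^2)$, $T = \phi(zz')$, and $Y = \phi(z'^2)$ are non-zero and have the following properties.
\begin{enumerate}
\item[(i)] Either $XY = T^2$, or $h(X/T)$ and $h(Y/T)$ are at most $C(1+\nu(T))$.
\item[(ii)] If $T$ is a unit of $\st{\OO_S}$, then $XY = T^2$.
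\end{enumerate}
\end{lemma}
\begin{proof}
The three elements are non-zero by Lem.~\ref{lem:nonzero}. Put $\lambda = 2$ if $z, z' \in A$, and $\lambda = \varepsilon^2$ otherwise. We claim that
\begin{equation}\label{eq:allsquares}
  \phi\big((\lambda^j z \pm z')^2\big) = \lambda^{2j}X \pm 2\lambda^j T + Y
\end{equation}
is a square in $\st{L}$ for all $j \in \N$. This is clear if $z, z' \in A$. Otherwise write $\varepsilon^j z = a + b\sqrt2$ with $a, b \in A$, so that $\varepsilon^{-j}z' = a - b\sqrt2$. The two elements~\eqref{eq:allsquares} are then $4\varepsilon^{2j}\phi(a^2)$ and $8\varepsilon^{2j}\phi(b^2)$, which proves the claim. Item (i) now follows from Prop.~\ref{prop:norm}.

For (ii), suppose that $\nu(T) = 0$ and $XY \ne T^2$. By (i) and Northcott's theorem, the polynomial $f(t) = (X/T)t^2 + 2t + Y/T$ has coefficients in $L$. Its two roots are distinct and non-zero. Hence $g(t) = f(t)f(\mu t)f(\mu^2 t)f(\mu^3 t)$ is square-free when $\mu$ is a sufficiently high power of $\lambda$. Each $Tf(\lambda^j)$ is a square in $\st{L}$, so each $g(\lambda^j)$ is a square in $L$. This contradicts Lem.~\ref{lem:faltings}.
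\end{proof}

The strategy from here on is as follows. Replacing $(z,z')$ by $(Nz, N^{-1}z')$, with $N \in \Gamma$, leaves $T$ unchanged. If $\phi(N^2)$ is large enough, we expect this to make $X$ too large for the second alternative in Lem.~\ref{lem:admissible}(i). We must therefore find a unit whose image under $\phi$ dominates that of a given element. The first step is to show that passing to a suitable multiple provides an upper bound.

\begin{lemma}\label{lem:dominate}
Let $x \in A$, let $\tau \in A$ be a regular multiple of $x(x+1)(x+2)(x+3)$, and put $H = 1+h(\phi(\tau))$. Then $h(\phi(x))$ and $h(\phi(x^2))$ are $O(H)$.
\end{lemma}
\begin{proof}
Let $T = \phi(\tau)$, and for $0 \le i \le 3$ let
\[
  X_i = \phi((x+i)^2) = \phi(x^2) + 2i\,\phi(x) + i^2 \, .
\]
Apply Lem.~\ref{lem:admissible} to the pair $(x+i,\, \tau/(x+i))$. We get $X_i \ne 0$. The first alternative in (i) gives $\nu(X_i) \le 2\nu(T)$, and in the second we use $\nu(X_i) \le \nu(T) + h(X_i/T)$. Either way $\nu(X_i) = O(H)$.

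For distinct $i, j, l$ we have
\[
  (j-l)X_i + (l-i)X_j + (i-j)X_l + (i-j)(j-l)(l-i) = 0 \, .
\]
Split this sum into minimal vanishing subsums. The last term is a non-zero integer, and shares its subsum with at least one other term. By Lem.~\ref{lem:evertse}, one of $X_i, X_j, X_l$ has height $O(H)$. As this holds for every triple, at least two of $X_0, \dots, X_3$ have height $O(H)$. Solving the corresponding two linear equations for $\phi(x)$ and $\phi(x^2)$ gives the result.
\end{proof}

The second step is the following proposition, which we prove in Sec.~\ref{sec:units}.

\begin{proposition}\label{prop:growth}
Every regular $w \in A$ has a regular multiple $\tau \in A$ with the following property: for each real $c$ there is $N \in \Gamma$ such that $h(\phi(N^2)) > c\,\big(1+h(\phi(\tau))\big)$.
\end{proposition}

\begin{proof}[Proof of Thm.~\ref{thm:consec}]
By Prop.~\ref{prop:reduction}, we must show that $D(x) = \phi(x^2) - \phi(x)^2$ vanishes for all $x \in A$. Since $D(px+1) = p^2D(x)$, we may assume that $x \equiv 1 \bmod p$. Then $w = x(x+1)(x+2)(x+3)$ is regular. Let $\tau$ be given by Prop.~\ref{prop:growth}, and put $H = 1+h(\phi(\tau))$.

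For $N \in \Gamma$, to be chosen shortly, consider the following polynomials over $\st{L}$:
\begin{align*}
  X(s) &= \phi(N^2)s^2 + 2\phi(N^2x)s + \phi(N^2x^2)\, ,\\
  Y(t) &= \phi(N^{-2})t^2 + 2\phi(N^{-2}x)t + \phi(N^{-2}x^2)\, ,\\
  T(s,t) &= (s+\phi(x))(t+\phi(x)) + D(x)\, .
\end{align*}
We evaluate them on the grid of points
\[
  (s,t) = \big(p(i+j\delta),\, p(i-j\delta)\big) \qquad (0 \le i, j \le 6)\, .
\]
At each grid point the pair $\big(N(x+s),\, N^{-1}(x+t)\big)$ is admissible, and the three elements attached to it in Lem.~\ref{lem:admissible} are $X(s)$, $T(s,t)$, and $Y(t)$. Call the point \emph{exceptional} if $X(s)Y(t) \ne T(s,t)^2$.

The values of $T$ on the grid do not depend on $N$, and have height $O(H)$ by Lem.~\ref{lem:dominate}. By Lem.~\ref{lem:admissible}(i), every exceptional point satisfies $h(X(s)) \le c_1H$, for a real constant $c_1$ independent of $N$. If three exceptional points have distinct first coordinates, then Lagrange interpolation bounds the leading coefficient of $X$:
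\[
  h(\phi(N^2)) \le c_2 H \, ,
\]
where $c_2$ is again real and independent of $N$. Using Prop.~\ref{prop:growth}, we choose $N$ so that this inequality fails.

The first coordinates of the exceptional points now lie in a set $\{s_1, s_2\}$. The polynomial $(s-s_1)(s-s_2)\big(X(s)Y(t) - T(s,t)^2\big)$ has total degree at most $6$ and vanishes on a $7 \times 7$ grid, so it is zero. Hence $X(s)Y(t) = T(s,t)^2$ identically. Comparing coefficients of $t^2$ gives
\[
  \phi(N^{-2})\,X(s) = (s+\phi(x))^2 \, .
\]
Thus $X(-\phi(x)) = 0$, and therefore $D(x)^2 = T(-\phi(x),t)^2 = 0$.
\end{proof}

\section{Units and Pell Equations}\label{sec:units}

It remains to establish Prop.~\ref{prop:growth}. In Case (1) we shall see that $\phi$ respects the powers of a suitable unit. In Case (2) we prove only a lower bound on their growth, for which we need the following lemma. Define integers $\alpha_n, \beta_n$ by $(3+2\sqrt2)^n = \alpha_n + \beta_n\sqrt2$, and observe that $\alpha_{2n} + 4\beta_n = (2\beta_n+1)^2$. The lemma is a partial converse to this identity.

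\begin{lemma}\label{lem:gap}
There is an integer $k_0 \ge 1$ with the following property. If $m, n$ are positive integers such that $2m - n \ge k_0$ and $\alpha_{2m} + 4\beta_n$ is a perfect square, then $2m \ge \frac{20}{19}\,n$.
\end{lemma}
\begin{proof}
Write $\varepsilon = 3+2\sqrt2$ and $k = 2m-n$. It is enough to show that $k > m/10$, so suppose that $1 \le k \le m/10$. Let $\alpha_{2m} + 4\beta_n = s^2$ with $s > 0$, and consider the following elements of $\Z[\sqrt2]$:
\[
  z = 2\sqrt2\,\varepsilon^{-k} \qquad\text{and}\qquad \omega = \sqrt2\, s\,\varepsilon^{-m} \, .
\]
We have $0 < z < 1/2$. From $2s^2 = \varepsilon^{2m} + \varepsilon^{-2m} + 2\sqrt2\,(\varepsilon^n - \varepsilon^{-n})$ we get
\[
  \omega^2 = 1 + z - 2\sqrt2\,\varepsilon^{k-4m} + \varepsilon^{-4m} \, .
\]
Hence $0 < \omega < 2$ and $|\omega - \sqrt{1+z}| \le 3\varepsilon^{k-4m}$. The conjugates satisfy $|\overline{z}| \le 3\varepsilon^k$ and $|\overline{\omega}| = \omega\varepsilon^{2m} \le 2\varepsilon^{2m}$.

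Put $b = \lceil m/k \rceil$, so that $m \le bk \le m+k$. By Lem.~\ref{lem:pade}(ii), there is $a \in \{3b, 3b+1\}$ such that
\[
  \Delta = P_{a,b}(z) - \omega\, Q_{a,b}(z) \in \Z[\sqrt2]
\]
is non-zero. Note that $(a+b+1)k \ge 4m$, that $ak \le 3m+4k$, and that $a \le 4b$. The bounds of Lem.~\ref{lem:pade} therefore give
\begin{align*}
  |\Delta| &\le 3 \cdot 64^a \big( (3\varepsilon^{-k})^{a+b+1} + \varepsilon^{k-4m} \big) \le c^{\,b}\,\varepsilon^{k-4m} \, ,\\
  |\overline{\Delta}| &\le 64^a \big( (3\varepsilon^k)^a + 2\varepsilon^{2m}(3\varepsilon^k)^b \big) \le c^{\,b}\,\varepsilon^{3m+4k} \, ,
\end{align*}
for an absolute constant $c > 1$. Now $\Delta\overline{\Delta}$ is a non-zero integer, while $b \le 2m/k$ and $5k \le m/2$. Hence
\[
  1 \le c^{2b}\varepsilon^{5k-m} \le \big(c^{4/k}\varepsilon^{-1/2}\big)^m \, ,
\]
which is false as soon as $k$ exceeds an absolute constant.
\end{proof}

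\begin{proof}[Proof of Prop.~\ref{prop:growth}]
Proper quotients of $R[\delta]$ are finite. So for any regular $w' \in A$ we can choose, coordinate by coordinate, a sequence $\xi \in \Gamma$ of \emph{positive} powers of $\varepsilon$ such that $\xi \equiv 1 \bmod w'$. We treat the two cases in turn.

\smallskip
\textbf{Case (1)}: Choose such a sequence with $\xi \equiv 1 \bmod w$. Then $\tau = \xi^2-1$ is a regular multiple of $w$. For $r \in \Z$ put $e_r = \phi(\xi^{2r})$. If $e_r$ is a unit of $\st{\OO_S}$, then Lem.~\ref{lem:admissible}(ii), applied to $(\xi^{r+1}, \xi^{r-1})$, gives
\[
  e_{r+1}\,e_{r-1} = e_r^2 \, ,
\]
so that $e_{r+1}$ is a unit too. Since $e_0 = 1$, induction yields $e_r = e_1^r$ for all $r \in \N$.

For $r \ge 1$ we have $e_1^r - 1 = \phi(\xi^{2r}-1) \ne 0$ by Lem.~\ref{lem:nonzero}. Thus $e_1$ is not a root of unity, and $h(e_1)$ is bounded below by a positive real number. It follows that
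\[
  1 + h(\phi(\tau)) = 1 + h(e_1-1) = O(h(e_1)) \, .
\]
On the other hand $h(\phi(\xi^{2r})) = r\,h(e_1)$, so $N = \xi^r$ is as required when $r$ is large.

\smallskip
\textbf{Case (2)}: The field $L$ is real quadratic or totally complex quartic, so $\OO_L^\times$ has rank one. By Lem.~\ref{lem:chevalley} there is an integer $M \ge 1$ such that every unit of $\OO_L$ congruent to $1$ modulo $M$ is an even power of $\varepsilon$. If $K = \Q(\sqrt{-d})$ with $d$ square-free, we also arrange that $M$ is divisible by an odd prime modulo which $-d$ is a non-residue. A rational integer that is a square in $K$ has the form $u^2$ or $-du^2$ with $u \in \Z$. So the following holds, trivially so if $K = \Q$:
\begin{itemize}
\item[$(\ast)$] A rational integer that is a square in $K$, and is congruent modulo $M$ to a power of $4$, is a square in $\Z$.
\end{itemize}

Choose $\xi$ as above with $\xi \equiv 1 \bmod 2Mw$. For $r \ge 0$ write
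\[
  \xi_r = \xi^{2^r} = a_r + b_r\sqrt2 \qquad (a_r, b_r \in A) \, .
\]
Then $\tau = b_1$ is a regular multiple of $w$. For $r \ge 1$, Lem.~\ref{lem:admissible}(ii), applied to $(\xi_{r-1}, \overline{\xi_{r-1}})$, gives $\phi(\xi_r)\,\phi(\overline{\xi_r}) = 1$. By~\eqref{eq:integral} both factors lie in $1 + M\,\st{\OO_L}$. Hence
\[
  \phi(\xi_r) = \varepsilon^{n_r} \quad\text{for some even } n_r \in \st{\Z} \, .
\]
In other words $\phi(a_r) = \alpha_{n_r}$ and $\phi(b_r) = \beta_{n_r}$. By~\eqref{eq:integral} again, these are congruent modulo $M$ to $1$ and $0$ respectively. Note also that $h(\phi(\tau)) = O(|n_1|)$.

If $n_1$ is not infinite, we can take $N$ to be a constant sequence $\varepsilon^l$ with $l$ large, since $\phi$ fixes $\Z[\sqrt2]$. So assume that $n_1$ is infinite. We claim that whenever $n_r$ is infinite,
\begin{equation}\label{eq:expand}
  |n_{r+1}| \ge \tfrac{20}{19}\,|n_r| \, .
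\end{equation}
Put $n = |n_r|$ and $2m = |n_{r+1}|$. From $a_r^2 - 2b_r^2 = 1$ we get $a_{r+1} = 1+4b_r^2$, and so for every $i \in \Z$,
\[
  \phi\big((2b_r+i)^2\big) = \alpha_{n_{r+1}} - 1 + 4i\,\beta_{n_r} + i^2 \, .
\]
Take $i = \pm 2^j$, and recall that $\alpha_{-l} = \alpha_l$ and $\beta_{-l} = -\beta_l$. By $(\ast)$, the elements
\[
  \alpha_{2m} - 1 \pm 2^{j+2}\beta_n + 4^j \qquad (j \in \N)
\]
are all squares in $\st{\Z}$. In particular they are non-negative. As $\beta_n$ is infinite, this shows that $\alpha_{2m}/\beta_n$ is infinite, and hence that $2m-n$ is positive and infinite. The case $j = 0$ shows that $\alpha_{2m}+4\beta_n$ is a square. Now~\eqref{eq:expand} follows from Lem.~\ref{lem:gap}.

By induction, $h(\phi(\xi_r^2)) = |n_{r+1}|\,h(\varepsilon) \ge (20/19)^r\,|n_1|\,h(\varepsilon)$. Thus $N = \xi_r$ is as required when $r$ is large.
\end{proof}

This completes the proof of Thm.~\ref{thm:consec}.

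\section{Undecidability}

\subsection{Encoding Polynomial Equations}

With Thm.~\ref{thm:consec} in place of~\eqref{eq:buchi}, B\"uchi's encoding of polynomial equations (see~\cite{Lip90} or~\cite[Sec.~5]{BNOVVW}) goes through over any number ring. We also remove the coefficients from $R$ by a standard argument with automorphisms; compare~\cite[Sec.~6]{MR}.

\begin{lemma}\label{lem:encode}
For each number ring $R$ there is an algorithm that converts a system of polynomial equations with coefficients in $R$ into a diagonal system with integer coefficients, preserving solvability and unsolvability in $R$.
\end{lemma}
\begin{proof}
Fix a finite presentation of the ring $R$, with generators $g_1, \dots, g_e$. Any tuple in $R$ that satisfies the defining relations determines an endomorphism $\sigma$ of $R$. As proper quotients of $R$ are finite, $\sigma$ is injective. It therefore extends to an automorphism of the field of fractions, which has finite order, and so $\sigma$ is an automorphism of $R$. We may thus write the coefficients as polynomials in the $g_l$, and replace the $g_l$ by unknowns subject to the defining relations, without affecting solvability.

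The system now has integer coefficients. Using fresh unknowns and the identity $2uv = (u+v)^2 - u^2 - v^2$, we reduce it to linear equations and equations of the form $v = u^2$. For each unknown $u$, take a fresh copy of the system $\Sigma$ of Thm.~\ref{thm:consec}, with unknowns $y_{u,0}, \dots, y_{u,n}$. Finally, multiply each of the former equations by $2$, and substitute $y_{u,0}^2$ for $u^2$ and $y_{u,1}^2 - y_{u,0}^2 - 1$ for $2u$.
\end{proof}

\subsection{Finitely Generated Rings}

We combine this with two theorems of Koymans and Pagano~\cite{KP} (see also~\cite{ABHS,Eis} and the survey~\cite{KPs}). First, the solvability of polynomial equations over any infinite finitely generated commutative ring, with coefficients in that ring, is undecidable. Second, $\Z$ is Diophantine over $\OO_K$ for every number field $K$.

\begin{theorem}\label{thm:undec}
The following hold.
\begin{enumerate}
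\item For every number ring $R$, multiplication is definable in $\langle R; 0, 1, +, \Sq\rangle$ by an existentially quantified conjunction of atomic formulas without parameters.
\item For every number ring $R$, it is undecidable whether a given diagonal system with integer coefficients has a solution in $R$.
\item For every finitely generated commutative ring $\Lambda$ of characteristic zero, it is undecidable whether a given diagonal system with coefficients in $\Lambda$ has a solution in $\Lambda$.
\item For every number field $K$ there are fixed diagonal quadratic forms $F_1, \dots, F_m$ with integer coefficients such that it is undecidable, given $b \in \Z^m$, whether the system $F_1 = b_1, \dots, F_m = b_m$ has a solution in $\OO_K$.
\end{enumerate}
\end{theorem}
\begin{proof}
For Item (1), we have $v = u^2$ if and only if $\Sigma$ has a solution with $y_0^2 = v$ and $y_1^2 = v+2u+1$. Replacing each $y_j^2$ by a variable constrained by $\Sq$ gives a formula of the required shape. Multiplication is then recovered from $2uv = (u+v)^2-u^2-v^2$.

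Item (2) follows from Lem.~\ref{lem:encode} and the undecidability of Hilbert's tenth problem over $R$.

For Item (3), the finitely generated $\Q$-algebra $\Lambda \otimes \Q$ is non-zero, so by the Nullstellensatz it maps onto a number field. The image of $\Lambda$ is a number ring $R = \Lambda/\mathfrak{p}$, where $\mathfrak{p} = (g_1, \dots, g_e)$ is a prime ideal not containing $2$. A diagonal equation $F(y) = b$ holds modulo $\mathfrak{p}$ if and only if there are $u_l, v_l \in \Lambda$ such that
\[
  2\big(F(y) - b\big) = \sum_{l=1}^{e} g_l\,(u_l^2 - v_l^2 - 1) \, .
\]
Indeed, the right-hand side lies in $\mathfrak{p}$; conversely, if $F(y)-b = \sum_l g_lv_l$, we take $u_l = v_l+1$. The displayed equation is diagonal, so the problem of Item (2) for $R$ reduces to the problem for $\Lambda$.

For Item (4), let $W \subseteq \Z$ be recursively enumerable but not computable. By Matiyasevich's theorem, and because $\Z$ is Diophantine over $\OO_K$, there is a fixed polynomial system over $\OO_K$ with a distinguished unknown $u$ whose possible values are exactly the elements of $W$. Apply the construction of Lem.~\ref{lem:encode} to this system; the set of possible values of $u$ is unchanged, since automorphisms fix $W$ pointwise. An integer $n$ then belongs to $W$ if and only if the resulting diagonal system remains solvable after adjoining the equation $y_{u,1}^2 - y_{u,0}^2 = 2n+1$.
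\end{proof}

\end{document}
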